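# The modified diagonal of a hyperkähler variety of Kummer type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a projective hyperkähler variety of dimension $2n$, deformation equivalent to a generalized Kummer variety. We prove that the modified diagonal $\Gamma^{2n+1}(X;o)$ vanishes in the rational Chow group for a suitable zero-cycle $o$ of degree one, as predicted by O'Grady. There is no restriction on the dimension, the polarization or the Picard lattice.

## 1. Introduction

Let $X$ be a smooth complex projective variety of positive dimension and let $o\in \mathrm{CH}_0(X)_{\mathbb Q}$ have degree $1$. For non-empty $I\subset\{1,\dots,m\}$, let $\Delta_I(X;o)$ be the product of the small diagonal in the factors indexed by $I$ and of $o$ in each remaining factor. The $m$-th *modified diagonal* is
$$\Gamma^m(X;o):=\sum_{I\ne\emptyset}(-1)^{m-|I|}\Delta_I(X;o)\in \mathrm{CH}(X^m)_{\mathbb Q}.$$
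These cycles were introduced for curves by Gross and Schoen [GrS]. Beauville and Voisin [BV] showed that $\Gamma^3(X;o)=0$ for a $K3$ surface and its canonical zero-cycle. Guided by Beauville's splitting principle [Be], O'Grady [OG] proposed the following.

**Conjecture 1.1.** *If $X$ is a projective hyperkähler variety of dimension $2n$, then $\Gamma^{2n+1}(X;o)=0$ for a suitable $o$.*

No smaller exponent is possible [OG, §2.1]. O'Grady treated the Hilbert square and cube of a $K3$ surface, and Voisin [Vo] treated all its Hilbert schemes. The conjecture is also known for Fano varieties of lines on cubic fourfolds, for the generalized Kummer variety $K_n(A)$ of an abelian surface (see [Fu, MY, FTV]), and for double EPW sextics [Xu]. The varieties $K_n(A)$ only fill divisors in the moduli spaces of their polarized deformations, which are called varieties *of Kummer type*. We settle this entire deformation class.

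**Theorem 1.2.** *Let $X$ be a projective hyperkähler variety of Kummer type, of dimension $2n\ge4$. There exists $o\in\mathrm{CH}_0(X)_{\mathbb Q}$ of degree $1$ such that*
$$\Gamma^{2n+1}(X;o)=0 .$$
*Moreover $(x-o)^{\times(n+1)}=0$ in $\mathrm{CH}_0(X^{n+1})_{\mathbb Q}$ for every $x\in X$.*

We follow Voisin in allowing $o$ to be a zero-cycle. O'Grady asks for a point, and we do not prove that $o$ is the class of a point. In any case all top intersections of divisors are multiples of $o$, by the argument of [OG, §2.1].

It suffices to treat a very general $X$. In Section 3 we realize it as the Albanese fibre of a moduli space of objects on a noncommutative abelian surface. The transcendental motive $\mathfrak t$ of a $K3$ surface acts by multiplication on the motives of all these moduli spaces, and on that of an abelian fourfold $J$. The main point is that this action raises degrees by at least $2$ at the level of Chow motives. For $J$ this is elementary. In Section 6 we link the moduli spaces by Lagrangian correspondences of extensions. In Section 7 we use invariant theory to carry the property from $J$ to all of them. The proof is completed in Section 8. Along the way we need that the motives involved are finite-dimensional, and we include a proof in Sections 3 and 4.

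Several ideas are borrowed. Deforming an abelian surface through its Kummer $K3$ category is due to Bayer, Perry, Pertusi and Zhao, see [Pe, Example 3.20]; we prove the local statement that we need. The bundle of Section 4 is the analogue of one used by Markman [Ma3], and related equivalences appear in [Mag, DWZ]. The correspondences of Section 6 are familiar from the theory of Hall algebras.

### 1.1. Conventions and notation

Chow motives are contravariant and, like cohomology, have complex coefficients. This does not affect the vanishing of a rational cycle. A motive has *coniveau* $\ge c$ if it is $W(-c)$ with $W$ effective. We write $D(\cdot)$ for perfect complexes.

Universal objects may be twisted. Their Chern characters are then defined up to a factor $e^\lambda$, with $\lambda$ a rational divisor class. A choice of this factor is called a *normalization*.

## 2. Preliminaries

### 2.1. Motives

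We will deal with finite-dimensional motives [Ki] for which homological and numerical equivalence agree. For these, decompositions of the homological motive lift to the Chow motive, and a morphism which is injective (surjective) in cohomology is split injective (surjective). Morphisms between summands of the motives $\mathfrak h^1$ of abelian varieties are determined by their action on cohomology. For dimension reasons, if $W$ is effective and $J$ is an abelian variety, then
$$\operatorname{Hom}(W(-c),\mathbf 1(-d))=0\quad(c>d),\qquad \operatorname{Hom}(W(-2),\mathfrak h^1(J))=0. \tag{2.1}$$

We use the Hodge conjecture for powers of varieties of Kummer type [FF2, WW]. We also use it for powers of their intermediate Jacobians, which are Weil fourfolds of discriminant $1$ [Ma2, FF1].

### 2.2. Moduli spaces on an abelian surface

Let $A$ be an abelian surface with a stability condition $\sigma$. The group $J_0=A\times\hat A$ and the involution $\iota=(-1)^*$ act on $D(A)$. Let $v$ be a primitive Mukai vector with $v^2=2n_v+2\ge6$, for which $\sigma$ is generic. We recall the following from [Y1, Y2, MYY].

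- The moduli space $M_v$ is smooth, projective, and deformation equivalent to $A^{[n_v+1]}\times\hat A$.
- An Albanese fibre $K_v$ is of Kummer type and dimension $2n_v$, with $H^2(K_v)=v^\perp$. We choose it $\iota$-stable.
- $M_v=(K_v\times J_0)/G_v$, where $G_v\subset J_0$ is finite.

For $\gamma\in H^*(A)$ let $x_i(\gamma)\in H^i(M_v)$ be the degree $i$ part of the Mukai pairing of $\gamma$ with the Chern character of the universal object. Here $i\equiv\deg\gamma \pmod 2$. If $(\delta,v)\neq0$, we may normalize so that $x_2(\delta)=0$.

These classes generate $H^*(M_v)$ [Ma1, MZ], so $\iota$ acts on $H^i(M_v)$ by $(-1)^i$. A comparison with Göttsche's formula shows that, for given $L$ and large $v^2$, the normalization is the only relation among the $x_i(\gamma)$, $i>0$, in degrees $\le L$.

### 2.3. Choice of a special point

Fix a component $\mathfrak M$ of the moduli space of polarized varieties of Kummer type. Pairs $(K_n(A),h)$ are dense in $\mathfrak M$ [MP]; take one with $A$ of Picard number $1$.

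Put $v_0=(1,0,-n-1)$. Let $\Lambda$ be the saturation of $\mathbb Zv_0+\mathbb Zh$ in $H^{\rm ev}(A,\mathbb Z)$. It is positive definite, say of discriminant $d_\Lambda$, and there are finitely many possibilities for $(\Lambda,v_0)$. Let $T=\Lambda^\perp$, a space of dimension $6$, and let $e$ generate the algebraic integral classes in $T$. By density we may take $|e^2|$ as large as we wish.

Let $\sigma$ be a stability condition whose central charge has kernel $\mathbb Re$. Suppose that an object of primitive class $v\in\Lambda$ is strictly semistable. A stable factor has class $av+be$, of non-negative square, with $0<a<1$ and $|b|\ge1/d_\Lambda$. Hence $\sigma$ is generic for $v$ whenever $d_\Lambda^2v^2<|e^2|$.

We call such a primitive $v$, with $v^2\geq 6$, a *charge*. For one generator $h_v$ of $v^\perp\cap\Lambda$, the class $D_v:=x_2(h_v)$ is ample on $M_v$. Since $h$ is ample, $K_{v_0}=K_n(A)$ [Y2].

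Our proof will use only finitely many vectors of $\Lambda$, chosen in terms of $(\Lambda,v_0)$ alone (Remark 6.4). We take $|e^2|$ so large that all of them are charges.

## 3. Noncommutative abelian surfaces

### 3.1. The deformation

**Proposition 3.1.** *There are a smooth pointed fourfold $(B,0)$, a projective family of $K3$ surfaces $\mathcal S\to B$, and a $\mathbb Z/2$-action on $D(\mathcal S)$, whose equivariant category $\mathcal A$ has fibre $D(A)$ at $0$ and has the following properties.*

1. *Each $M_v$ extends to a smooth projective family over $B$, open in the moduli space of simple objects of $\mathcal A$.*
2. *$J_0$ extends to an abelian scheme $J$ of autoequivalences. Its universal kernel gives an equivalence $D(J,\alpha)\simeq\operatorname{Fun}_B(\mathcal A,\mathcal A)$, for a Brauer class $\alpha$.*
3. *$T$ is the transcendental cohomology of a very general fibre of $\mathcal S$, and the family $K_{v_0}\to B$ dominates $\mathfrak M$.*

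*Proof.* We have $D(\operatorname{Km}A)=D(A)^{\langle\iota\rangle}$ by [BKR]. This category has a dual involution $s$, whose equivariant category is $D(A)$ [El]. Induction embeds $T$, up to scale, in the $s$-invariant part of the Mukai lattice.

The orthogonal complement of $T$ is algebraic, of signature $(2,16)$, and its discriminant group has at most $6$ generators. It therefore contains a hyperbolic plane. As $|e^2|$ is large, $T$ contains no algebraic $(-2)$-class. By the surjectivity of the period map and the derived Torelli theorem, $D(\operatorname{Km}A)\simeq D(S_0)$ for a $K3$ surface $S_0$ with $T\subset H^2(S_0)$ and an ample class in $T^\perp$.

Let $\mathcal S\to B$ be the deformation of $S_0$ along which $T^\perp$ stays algebraic. We will freely replace $B$ by an étale neighbourhood of $0$. The class of the kernel of $s$ stays Hodge, so $s$ deforms [HMS, AT]. It does so uniquely, because $HH^1(S_0)=0$, and hence $s^2\simeq\mathrm{id}$. The obstruction to obtaining a group action lies in $H^3(\mathbb Z/2,\mathbb G_m)=\{\pm1\}$ and vanishes at $0$. We obtain a smooth proper category $\mathcal A$, with dual involution $\iota$. It is 2-Calabi–Yau because $s$ is symplectic [BO].

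Let $E$ be a simple object with class in $\Lambda$. Its obstructions lie in $\operatorname{Ext}^2(E,E)=\mathbb C$, and the trace on $S_0$ is injective on this space. The trace of an obstruction is the obstruction to deforming the determinant, which vanishes. So the space of simple objects is smooth over $B$ along $M_v$. The class $D_v$ extends as a determinant of cohomology against lifted objects. The formal completion along $M_v$ is therefore projective, and it algebraizes together with its universal object.

The module $HH^1(\mathcal A/B)$ is a Hochschild homology group, so it is locally free and commutes with base change. As the characteristic is zero, the group of autoequivalences is formally smooth along its identity component. This gives a formal abelian scheme extending $J_0$. It is projective because an orbit map to $M_{v_0}$ is finite.

Artin approximation spreads these finitely many data over $B$. The functor in (2) is an equivalence at $0$ by Mukai's theorem, hence near $0$. Similarly, the vanishing of negative Ext groups, and of morphisms between distinct objects of $M_v$, persists near $0$. Lastly, the universal object embeds $T$ in $H^2(K_{v_0})$ as a variation of Hodge structure. Thus (3) follows from the local Torelli theorem. ∎

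From now on we fix a very general $b\in B$ and write $S,\mathcal A,J,M_v,K_v$ for the fibres at $b$. Cohomology classes are transported from $0$. Let $\mathfrak t$ be the transcendental motive of $S$, and put
$$\mathfrak k_v:=\mathfrak h(K_v)^{G_v}(n_v),\qquad H_v:=H^*(K_v)^{G_v}.$$
Translations by torsion points act trivially on $\mathfrak h(J)$, so $\mathfrak h(M_v)=\mathfrak h(K_v)^{G_v}\otimes\mathfrak h(J)$.

Let $\mathbf M$ be the rigid pseudo-abelian tensor category generated by $\mathfrak h^1(J)$. The classes $x_1$ and $x_3$ show that $J$ is isogenous to the intermediate Jacobian of $K_{v_0}$. So the Hodge conjecture holds in $\mathbf M$.

### 3.2. Motives of the moduli spaces

**Proposition 3.2.** *The motives $\mathfrak t$ and $\mathfrak h(M_v)$ belong to $\mathbf M$.*

*Proof.* Let $U(\cdot)$ denote the noncommutative motive. With our coefficients it ignores Brauer classes, and Chow motives modulo Tate twists embed fully faithfully in noncommutative motives [Ta].

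Fix an $\iota$-invariant $P\in M_{v_0}$. The functor $\mathcal A\to\operatorname{Fun}(\mathcal A,\mathcal A)$ given by $E\mapsto R\mathrm{Hom}(P,-)\otimes E$, followed by evaluation at $P$, induces multiplication by $\chi(P,P)\ne0$. So $U(\mathcal A)$ is a summand of $U(J)$. The involution $s$ acts trivially on $\mathfrak t$ by Bloch's conjecture for symplectic autoequivalences, proved in [LYZ] for Picard number at least $3$. Hence $\mathfrak t$ is a summand of $U(\mathcal A)$.

For $M_v$ we argue as Bülles does [Bü]. Let $\mathcal U_v$ be the universal object. The diagonal is the Chern class of degree $\dim M_v$ of $-R\mathrm{Hom}(\mathcal U_v,\mathcal U_v)$ [Ma1, MZ]. The Chern character of this complex factors through $U(\mathcal A)$, hence through Tate twists of $\mathfrak h(J)$. Products of its components factor through Tate twists of powers of $\mathfrak h(J)$. ∎

**Corollary 3.3.** *Let $Y$ be a projective $K3$ surface whose rational transcendental lattice embeds in the sum of two hyperbolic planes and a negative definite plane. Then $\mathfrak h(Y)$ is finite-dimensional.*

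*Proof.* By varying $n$ and $h$ we obtain every such rational quadratic space as the transcendental space of $S$. Thus $Y$ is isogenous to a specialization of some $S$, and isogenous $K3$ surfaces have isomorphic motives [Hu]. ∎

### 3.3. The action of $\mathfrak t$

For $E\in\mathcal A$ let $c(E)\in\mathrm{CH}_0(\mathfrak t)$ be the transcendental part of $\mathrm{ch}_2$ of the underlying complex on $S$. It is additive in $E$ and $\iota$-invariant. The universal object gives a corresponding morphism $\tau_v\colon\mathfrak t\to\mathfrak h(M_v)$. In cohomology $\tau_v$ is $x_2|_T$, up to a fixed scalar.

**Remark 3.4.** A morphism $\mathfrak t\to\mathfrak h(Y)$ which vanishes at the general points of $Y$ is zero. Indeed, by the Bloch–Srinivas argument it comes from a divisor class on $D\times S$, where $D$ resolves a divisor of $Y$. Such a class has no $\mathfrak t$-component.

**Lemma 3.5.** *On $K_v\times J$ we have $\tau_v=\tau_v^K+\tau_v^J$, with $\tau_v^K\colon\mathfrak t\to\mathfrak h(K_v)^{G_v}$ and $\tau_v^J\colon\mathfrak t\to\mathfrak h^2(J)$.*

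*Proof.* Let $\mathcal P$ be the family $(jP)_{j\in J}$. Then $R\mathrm{Hom}(\mathcal P,-)$ maps the $\iota$-anti-invariant part of $U(\mathcal A)$ to $\mathfrak h^1(J)$. On periodic cyclic homology at $0$, this map is dual to Clifford multiplication $H_1(J_0)\to H^{\rm odd}(A)$ on $v_0$. That is bijective since $v_0^2\neq0$. By finite-dimensionality the map of motives is an isomorphism. So the anti-invariant part of $K_0(\mathcal A)\otimes\mathbb C$ is detected by $\operatorname{Pic}^0(J)\otimes\mathbb C$.

The induced map $M_v\to\operatorname{Pic}(J)$ factors through the Albanese map. Let $z$ be either $[E]-[E']$ with $E,E'\in K_v$, or a second difference $(j-1)(j'-1)[E]$. Then every translate of $z$ is $\iota$-invariant. As $\iota j\iota=-j$, we get $jz=(-j)z$ for all $j$. Since $J$ is divisible, it fixes $z$.

It follows that $q(j)=c(jE)-c(E)$ is independent of $E\in K_v$ and has vanishing third differences. It is also even, so $q(2j)=4q(j)$. Now apply Remark 3.4. ∎

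Let $\mathfrak g\simeq\mathfrak{so}_8$ be the orthogonal Lie algebra of the sum of $T$ and a hyperbolic plane. It is graded in degrees $-2,0,2$ by an element $\mathbf h$, with $\mathfrak g_2=T$ and $\mathfrak g_0=\mathfrak{so}(T)\oplus\mathbb C\mathbf h$.

Multiplication by $T$ extends to an action of $\mathfrak g$ on $H_v$ [LL, Ve]. It also extends on $H^*(J)$, by [KSV]: the class $\tau_v^J(t)$ is the form $(a,b)\mapsto(t,a\cdot b\cdot v)$, which comes from a Clifford action of $T$ on $H_1(J)$. In both cases $\mathbf h$ is the degree measured from the middle, and the Weil operator lies in $\mathfrak{so}(T)$. We let $V_v\subset H_v$ be the submodule generated by $1$. It is irreducible and has multiplicity one.

## 4. The non-invariant part

Let $G\simeq(\mathbb Z/(n+1))^4$ be the group of translations of $K_n(A)$. It acts on all deformations [HT], and it equals $G_{v_0}$. Write $\mathfrak h(X)=\mathfrak h(X)^G\oplus\mathfrak v$.

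**Proposition 4.1.** *Projective varieties of Kummer type have finite-dimensional motives. For very general $X\in\mathfrak M$, the motive $\mathfrak v$ has coniveau $\ge2$.*

*Proof.* We argue by induction on $n\geq2$. Finite-dimensionality specializes, so we may assume that $X$ is very general and close to $K=K_n(A)$. Let $K'=K_n(\hat A)$, with group of translations $G'$.

*Step 1: an equivalence.* Let $Y\subset A^{n+1}$ and $Y'\subset\hat A^{n+1}$ be the kernels of the sum maps. The dual of $Y$ is $Y'/G'$. The Poincaré bundle and the McKay equivalences [BKR, Ha] give an equivalence $D(K)\simeq D([K'/G'])$. Its kernel $\mathcal E$ is a vector bundle, since isospectral Hilbert schemes are finite and flat over Hilbert schemes. For $g\in G$ we have $(g\times1)^*\mathcal E\simeq\mathcal E\otimes\chi_g$, where $g\mapsto\chi_g$ is the Weil duality between $G$ and $G'$. Therefore, on $K\times K$,
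$$Rp_{13*}\mathcal Hom(p_{12}^*\mathcal E,p_{32}^*\mathcal E)\simeq\bigoplus_{g\in G}\chi_g\otimes\mathcal O_{\mathrm{graph}(g)}[-2n]. \tag{4.1}$$

*Step 2: deformation.* Non-trivial elements of $G'$ have fixed loci of codimension at least $4$. By [ACH] the equivalence thus gives
$$\operatorname{Ext}^2(\mathcal E,\mathcal E)^{G'}=HH^2([K'/G'])=H^2(\mathcal O_{K'})\oplus H^1(T_{K'})\oplus H^0(\wedge^2T_{K'}).$$
The first summand acts by scalars and the second through the Atiyah class [To]. Both act trivially on the structure sheaves of points.

A non-zero scalar class in $H^2(\mathcal O_K)$ acts non-trivially on the bundles $\mathcal E|_{K\times\{y\}}$. So it has a non-zero component $\pi$ in the third summand. This has two consequences. First, $H^1(T_{K'})$ surjects onto the trace-free part of $\operatorname{Ext}^2(\mathcal E,\mathcal E)^{G'}$. Second, taking traces, the contraction of $\pi$ with $\mathrm{ch}_2(\mathcal E)$ has a non-zero component in $H^2(\mathcal O_K)$. Hence the component $\varphi\in H^2(K)\otimes H^2(K')$ of $c_2(\mathcal End\,\mathcal E)$ is non-zero.

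By the first consequence, any obstruction to deforming $\mathbb P(\mathcal E)$ equivariantly can be cancelled by changing the deformation of $K'$. So the Kuranishi space of $(K,K',\mathbb P(\mathcal E))$ is smooth over that of $K$. We obtain a deformation $X'$ of $K'$ and a twisted bundle on $X\times X'$. The class $\varphi$ stays Hodge over all deformations of $K$, so it is a similarity between the second cohomology groups. Thus $X'$ has a divisor class of positive square, and it is projective.

Each isotypic part of (4.1) deforms to a twisted line bundle on the graph of $g$, with trivial rational first Chern class. Take the trace of $g'\in G'$ and apply the Lefschetz–Riemann–Roch formula. This shows that the projector $|G|^{-1}\sum_g\chi_g(g')[\mathrm{graph}(g)]$ factors through Tate twists of $\mathfrak h(F)$, where $F=(X')^{g'}$. So every isotypic part $\mathfrak h(X)_\chi$, with $\chi$ of order $d>1$, is a summand of $\bigoplus_k\mathfrak h(F)(-k)$ for some $g'$ of order $d$.

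*Step 3: conclusion.* Put $r=(n+1)/d$. The components of $F$ have dimension $2r-2$. They are points, $K3$ surfaces, or varieties of Kummer type. A $K3$ component deforms with every deformation of $X'$, so restriction from $H^2(X')$ is a similarity onto its image, and Corollary 3.3 applies. With the inductive hypothesis, $\mathfrak h(F)$ is finite-dimensional in all cases. Together with Proposition 3.2, this shows that $\mathfrak h(X)$ is finite-dimensional.

By hard Lefschetz, $\mathfrak h(X)_\chi$ is a sum of summands of motives $\mathfrak h^i(F)(-k)$ with $i\le2r-2$. By [GöS], its cohomology starts in degree $2(n+1-r)$, where it has dimension one. Hence $k\ge n+2-2r$.

This gives $k\geq2$, except possibly when $d=2$ and the degree is $n+1$. In that case the summand has rank one and is spanned by a Hodge class. So it is $\mathbf 1(-\frac{n+1}2)$, and $\frac{n+1}2\ge2$. ∎

## 5. Good modules

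A *module* is an object $N\in\mathbf M$ with a morphism $\epsilon\colon\mathfrak t\otimes N\to N$, subject to one condition. The action of $T$ on $H^*(N)$ must extend to $\mathfrak g$, with $\mathbf h$ acting as the degree and with the Weil operator as in §3.3. Examples are $\mathfrak k_v$ and $\mathfrak h(J)(2)$, with multiplication by $\tau_v^K$ and $\tau_v^J$ respectively.

Modules have tensor products and duals, defined as for representations of a Lie algebra. We write $N^-$ for $(N,-\epsilon)$; Poincaré duality reads $\mathfrak k_v^\vee=\mathfrak k_v^-$. Morphisms of modules are $\mathfrak g$-linear in cohomology. A morphism from a motive $W$ to $N$ is *invariant* if $\epsilon$ kills it.

**Definition 5.1.** A module is *good* if $N=\bigoplus N^i$, where $N^i$ has cohomology only in degree $i$, and $\epsilon(\mathfrak t\otimes F^i)\subset F^{i+2}$ for $F^i:=\bigoplus_{j\ge i}N^j$.

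Good modules are closed under sums, tensor products, duals and $N\mapsto N^-$. By Lemma 3.5, $\mathfrak h(J)(2)$ is good.

**Lemma 5.2.** *Let $N$ be good and let $f\colon W\to N$ be invariant.*

1. *The morphism $f$ lands in $F^0$. In particular, morphisms between good modules preserve $F$.*
2. *If $W$ has coniveau $\ge1$, then $f$ lands in $F^1$. Its component in $N^1$ lands in a summand $P(N)$, independent of $f$, which is a summand of a sum of copies of $\mathfrak h^1(J)$.*
3. *If $W$ has coniveau $\ge2$, then $f$ lands in $F^2$.*

*Proof.* The lowest component of $f$, say in $N^i$, is killed by the map $N^i\to\mathfrak t^\vee\otimes N^{i+2}$ induced by $\epsilon$. Split off a maximal summand on which this map is split injective. We see that the lowest component lands in a complementary summand $P^i$, whose cohomology is the kernel of $T$ on $H^i(N)$.

For $i<0$ this kernel is zero. For $i=0$ it consists of $\mathfrak g$-invariants. For $i=1$ it consists of the top vectors of half-spin representations of $\mathfrak g$, so it is a sum of half-spin representations of $\mathfrak{so}(T)$. Both of these occur in $H^1(J)$. By the Hodge conjecture in $\mathbf M$, the motive $P^0$ is a sum of copies of $\mathbf 1$, and $P(N):=P^1$ is as stated. Now apply (2.1). ∎

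**Lemma 5.3.** *Suppose that some morphism from a good module to $\mathfrak k_v\otimes\mathfrak k_v^\vee$ is surjective in cohomology. Then $\mathfrak k_v$ becomes good after we subtract a constant $z_v\colon\mathfrak t\to\mathbf 1$ from $\tau_v^K$.*

*Proof.* Put $E=\mathfrak k_v\otimes\mathfrak k_v^\vee$. Dualizing the given morphism, we get $N\to E\to N'$ with $N,N'$ good and the second map split injective. The composite preserves $F$.

Choose summands $C^i\subset N^i$ such that $\bigoplus C^i\to E$ is an isomorphism. The maps $C^i\to N'^i$ are split injective. Hence a morphism to $E$ lands in $\bigoplus_{j\ge i}C^j$ exactly when its image in $N'$ lands in $F^i$. So $E$ is good.

The unit and the product of $E$ preserve $F$. We may therefore lift the Künneth projectors to orthogonal idempotents $\pi_a$ in $\operatorname{Hom}(\mathbf 1,F^0E)$. Let $\mathfrak k_v=\bigoplus\mathfrak k^a$ be the resulting decomposition. Then $F^iE=\bigoplus_{b-a\ge i}\mathfrak k^b\otimes(\mathfrak k^a)^\vee$.

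Since $[\epsilon,\pi_a]$ lands in $F^2E$, the off-diagonal blocks of $\epsilon$ raise degrees by at least $2$. It follows that the diagonal part of $\epsilon$ commutes with all of $E$. As $\mathfrak k^{-2n_v}$ is a Tate motive of rank one, this diagonal part is a constant. ∎

## 6. Extensions

### 6.1. Nearly orthogonal charges

Let $v$ be a charge. Write $(v,\Lambda)=g_v\mathbb Z$ with $g_v>0$, and put $a_v=v^2/g_v$. Notice that $g_v$ divides $d_\Lambda$.

**Lemma 6.1.** *Let $\kappa\ne0,-a_v$ be prime to $a_v$, and let $k=g_v\kappa$. There is a non-constant arithmetic progression $w_m\in\Lambda$, with difference a multiple of $h_v$, such that $(v,w_m)=k$ and both $w_m$ and $u_m:=v+w_m$ are primitive.*

*Proof.* Complete $v$ to a basis $v,v'$ and write $w=pv+qv'$. The solutions of $(v,w)=k$ form a progression in which $q$ moves in steps of $a_v$. Moreover $\gcd(p,q)$ divides $\kappa$, and $\gcd(p+1,q)$ divides $\kappa+a_v$. Both $\kappa$ and $\kappa+a_v$ are prime to $a_v$, so $q$ is prime to both along a subprogression. ∎

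We abbreviate $w=w_m$ and $u=u_m$. We orient the progression so that, for $m\gg0$, the phases of $E\in M_v$ and $F\in M_w$ satisfy $\phi(E)<\phi(F)<\phi(E)+1$.

### 6.2. The correspondence

On $M_v\times M_w$ the complex $C=R\mathrm{Hom}(\mathcal U_w,\mathcal U_v)$ has rank $-k$. It is represented by twisted bundles $C^1\to C^2$ in degrees $1$ and $2$.

Let $Z\subset\mathbb P(C^1)$ be the zero locus of $\mathcal O(-1)\to C^2$. It parametrizes non-split extensions $E\to Q\to F$. Its localized top Chern class has dimension $\frac12\dim(M_v\times M_w\times M_u)$. Let $Z^\circ\subset Z$ be the open set where $Q\in M_u$, and let $\Sigma\subset M_w$ be the image of $Z\setminus Z^\circ$.

**Lemma 6.2.** *The codimension of $\Sigma$ tends to infinity with $m$.*

*Proof.* By semicontinuity we may work on $A$. Suppose that $Q$ is not stable, and let $u_1,\dots,u_r$, with $r\ge2$, be the classes of its stable factors. Their phases lie in $[\phi(E),\phi(F)]$. So their projections to $\Lambda_{\mathbb Q}$ have the form $\alpha_iv+\beta_iw$, with $\alpha_i,\beta_i\ge0$ and $\sum\alpha_i=\sum\beta_i=1$.

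No $\beta_i$ vanishes. Otherwise $Q$ would have a stable quotient of phase $\phi(E)$. The object $F$ has no non-zero map to this quotient, so $E$ would map isomorphically onto it and the extension would split.

Hence $\beta_i\ge1/d$ with $d=O(m)$, which gives $1-\sum\beta_i^2\ge(r-1)/2d$. As $e^2<0$, we obtain
$$\sum_i\Big(\frac{u_i^2}2+1\Big)\le\frac{w^2}2-(r-1)\Big(\frac{w^2}{4d}-1\Big)+O(1).$$

Mukai's symplectic form is a Künneth component of $\mathrm{ch}_2$, so it is additive in extensions. The tuples formed by $E$, $F$ and the stable factors of $Q$ therefore sweep out an isotropic subset of the product of the corresponding moduli spaces, where the forms on the last $r$ factors are negated. This subset has at most half the dimension of the product. Thus
$$\dim\Sigma\le\dim M_w-w^2/4d+O(1).$$
Since $w^2$ grows like $m^2$, the lemma follows. ∎

Choose a cycle representing the localized class and restrict it to $Z^\circ$. Take the closure of the graph of $Q$ over it, and push forward. We obtain
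$$\Omega\in\mathrm{CH}(M_v\times M_w\times M_u).$$
Since $c(Q)=c(E)+c(F)$, Remark 3.4 shows that $\tau_v+\tau_w-\tau_u$ vanishes on a resolution of each component of this cycle. So $\Omega$ is an *invariant* element of $\mathfrak h(M_v)\otimes\mathfrak h(M_w)\otimes\mathfrak h(M_u)^-$, suitably Tate twisted. By Poincaré duality it also defines an invariant element $\Omega^\vee$ of the dual module.

For $\psi\in H_*(M_w)$ and $a\in H^*(M_u)$, let $\Omega(\psi,a)\in H^*(M_v)$ denote the contraction. We identify homology with cohomology by Poincaré duality.

Write $y_i(\gamma)$ for the tautological classes of $M_w$, and normalize by $x_2(h_u)=y_2(h_u)=0$. Then $D_u$ restricts on $Z^\circ$ to a non-zero multiple of $c_1(\mathcal O(1))$. By Lemma 6.2, for $\psi$ of bounded homological degree and $m\gg0$ we have, up to a non-zero scalar,
$$\Omega(\psi,D_u^i)=\psi\cap c_{i+1-k}(C). \tag{6.1}$$

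### 6.3. Generation

Call $\Omega$ *positive* if $\kappa=1$. Call a subspace of $H^*(M_v)=H_v\otimes H^*(J)$ *stable* if it is preserved by $\mathfrak g$ and by $\operatorname{End}H^*(J)$. Equivalently, it is the tensor product of a $\mathfrak g$-submodule of $H_v$ with $H^*(J)$.

**Proposition 6.3.** *Fix $L$. Suppose that stable subspaces $W_v\subset H^*(M_v)$ satisfy the following conditions.*

1. *If $v^2$ is large, then $D_v^i\in W_v$ for $0\le i\le L+d_\Lambda$.*
2. *For every $v$ and $m\gg0$, the positive correspondence satisfies $\Omega(W_w\cap H_{\le L}(M_w),W_u)\subset W_v$.*

*Then $H^{\le L}(M_v)\subset W_v$ for every $v$.*

*Proof.* We prove that $H^\ell(M_v)\subset W_v$ for all $v$, by induction on $\ell\le L$. The case $\ell=0$ is (6.1) with $i=k-1$, and $\ell=1$ follows by stability.

Let $\ell\geq2$. The inductive hypothesis and $\mathfrak g$-stability give $H_{\le\ell-2}(M_w)\subset W_w$. By (6.1), the degree $\ell$ part of $\psi\cap c(C)$ lies in $W_v$ for every $\psi\in H_{\le\ell-2}(M_w)$.

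By §2.2 we may take for $\psi$ any functional of degree $\le\ell-2$ on the free graded-commutative algebra in the $y_i(\gamma)$, $i>0$. The normalization of the $y_i$ can be ignored here, because twisting $C$ by $e^\lambda$ replaces $c_j(C)$ by a combination of the classes $\lambda^ic_{j-i}(C)$.

Let $\gamma$ and $\gamma^*$ run over dual bases of $H^*(A)$. After rescaling the generators by non-zero constants, Riemann–Roch gives
$$c(C)=\exp\sum_{i+i'>0}\Big(\frac{i+i'}2-1\Big)!\,\sum_\gamma x_i(\gamma)\,y_{i'}(\gamma^*).$$
Put $p=\lceil i/2\rceil$ and $p'=\lceil i'/2\rceil$. For $i,i'>0$, the factorial is $p!$ in the even case, or $(p-1)!$ in the odd case, times a polynomial in $p$ of degree $p'-1$. Consequently a suitable combination of a constant and of the derivatives $\partial/\partial y_{i'}(\gamma^*)$, $0<i'\le i$, multiplies $c(C)$ by a series
$$x_i(\gamma)+b_i\,x_{i+2}(\gamma)+\cdots,\qquad b_i\neq0 .$$

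Let $\partial$ be the derivation of the free algebra given by $x_i(\gamma)\mapsto b_ix_{i+2}(\gamma)$. Apply products of the above operators and then set the $y_{i}$, $i>0$, equal to zero. We find that
$$\partial\mu\pm x_2(w)\,\mu\in W_v\quad\text{for every monomial $\mu$ of degree }\ell-2. \tag{6.2}$$

As $m\to\infty$, our normalization of the $x_i$ tends to the one given by $x_2(v)=0$, and $x_2(w)/m$ tends to a non-zero multiple of $D_v$. Dividing (6.2) by $m$, we obtain $D_v\cdot H^{\ell-2}(M_v)\subset W_v$. Hence also $\partial\mu\in W_v$.

Now consider a monomial of degree $\ell$, and let $x_i(\gamma)$ be a factor of least degree. If $i\le2$, the monomial lies in $W_v$ by stability and by what we have just proved. If $i\ge3$, let $\mu$ be obtained by replacing that factor with $x_{i-2}(\gamma)$. Then $\partial\mu$ is a non-zero multiple of our monomial, plus monomials with a factor of degree $i-2$. We conclude by induction on $i$. ∎

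**Remark 6.4.** The classes whose limits we take, here and in Section 7, are rational functions of $m$. Their degrees are bounded in terms of $L$ and $v$. A subspace which contains enough values of such a function contains its limit. Moreover, every threshold "$m\gg0$" depends only on lattice data. So for given $v$ and $L$ the arguments use only finitely many vectors of $\Lambda$, as announced in §2.3.

## 7. The filtration on the motive

**Theorem 7.1.** *For every $v$, the module $\mathfrak k_v$ is good after we subtract a constant from $\tau_v^K$.*

Let $\mathcal R_v\subset\operatorname{End}H_v$ be the sum of the images, in cohomology, of all morphisms from good modules to $\mathfrak k_v\otimes\mathfrak k_v^\vee$. It is a subalgebra, stable under $\mathfrak g$ and under transposition. By Lemma 5.3 we must prove that $\mathcal R_v=\operatorname{End}H_v$.

### 7.1. The submodule generated by $1$

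Write $D_v=h+\theta$ on $K_v\times J$; both summands are ample.

Suppose that $v^2$ is large. Then we may choose $\kappa<0$ in Lemma 6.1 so that $j:=1-k$ is at most $n_v$ and exceeds any bound fixed in advance. We take $j\ge3$. By (6.1), $\Omega(\mathrm{pt},1)$ is a polynomial in $m$, and
$$m^{-j}\,\Omega(\mathrm{pt},1)\longrightarrow\text{a non-zero multiple of }(h+\theta)^j. \tag{7.1}$$
If $\omega$ is the symplectic form, then $\int h^{2i}(\omega\bar\omega)^{n_v-i}\neq0$. So $h^{2i}$ has a non-zero component in $V_v$. Thus, for $m\gg0$:

$(*)$ The component of $\Omega$ in $V_v\otimes H^0(K_w)\otimes H^{\rm top}(K_u)\otimes H^*(J^3)$ is non-zero in two different degrees of $V_v$.

**Proposition 7.2.** *If $v^2$ is large, then $\operatorname{End}V_v\subset\mathcal R_v$.*

*Proof.* Expand $\Omega$ and $\Omega^\vee$ in a basis of $H^*(J^3)$. This gives a finite tuple $\xi$ of tensors in $H_v\otimes H_w\otimes H_u^\vee$ and in its dual. Let $\mathbb G$ be the product of the general linear groups of the even and odd parts of $H_v$, $H_w$ and $H_u$.

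Any contraction of copies of $\Omega$, of $\Omega^\vee$ and of the projectors $(1\pm\iota)/2$ is a morphism of modules. Leave all the factors $\mathfrak h(J)$ uncontracted, and recall that they are good. The first fundamental theorem of invariant theory then gives
$$\Phi(\xi)\in\mathcal R_v\quad\text{for every $\mathbb G$-equivariant polynomial map $\Phi$ with values in }\operatorname{End}H_v. \tag{7.2}$$

*Step 1: passage to a closed orbit.* The simply connected group $\mathbb S$ with Lie algebra $\mathfrak g$ acts on the tuples, normalizes $\mathbb G$, and fixes $\xi$. By [Ke, Corollary 4.5] there is a one-parameter subgroup $\lambda$ of $\mathbb G$, commuting with $\mathbb S$, such that $\xi_0=\lim_{t\to0}\lambda(t)\xi$ exists and has a closed orbit.

By multiplicity one, $\lambda$ acts by scalars on $V_v$, $V_w$ and $V_u$. The components of $\Omega$ and $\Omega^\vee$ on these three spaces are non-zero by $(*)$, and they have opposite $\lambda$-weights. Both weights must therefore be zero, and so $(*)$ holds for $\xi_0$.

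The stabilizer $\mathbb K\subset\mathbb G$ of $\xi_0$ is reductive and is normalized by $\mathbb S$.

*Step 2: $\mathbb K$ acts on $V_v$ by scalars.* Let $\rho\colon\mathfrak g\to\operatorname{Lie}\mathbb G$ be the given action. Since $\mathfrak g$ acts on $\operatorname{Lie}\mathbb K$ by inner derivations, we have $\rho=\rho'+\rho''$, where $\rho''\colon\mathfrak g\to\operatorname{Lie}\mathbb K$ is a homomorphism and $\rho'$ commutes with $\operatorname{Lie}\mathbb K$. In fact $\rho'(\mathbb S)$ commutes with all of $\mathbb K$. Indeed its commutator with a given element of $\mathbb K$ is a homomorphism from $\mathbb S$ to the centre of $\mathbb K^\circ$, and so is trivial.

Under $\rho'\times\rho''$, the class $1\in H_v$ generates an irreducible module $V'\otimes V''$. If both factors were non-trivial, $H^2(K_v)$ would contain two copies of $T$. But it has dimension $7$, so one factor is trivial.

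Suppose that $V'$ is trivial. Then $\rho''(\mathbf h)$ acts on $V_v$ as the degree operator, and it acts by scalars on $H^0(K_w)$ and $H^{\rm top}(K_u)$. It also kills every tensor of $\xi_0$. This contradicts $(*)$.

So $V''$ is trivial, and $V_v$ is $\rho'$-irreducible. Its $\rho'$-isotypic component is $V_v\otimes V'''$ for some $\rho''$-module $V'''$. As $H_v$ starts with the line $H^0$, the module $V'''$ is trivial of dimension one. Hence $\mathbb K$ preserves $V_v$ and its complement, and acts on $V_v$ by scalars.

*Step 3: conclusion.* Let $q\in\operatorname{End}V_v$ be the operator of lowest degree, which sends the point class to $1$. It is $\mathbb K$-invariant. As the orbit of $\xi_0$ is closed, $q=\Phi(\xi_0)$ for some equivariant polynomial map $\Phi$.

The block $\operatorname{End}V_v$ is fixed by $\lambda$, so the corresponding block of $\Phi(\xi)$ is also $q$. Thus $q$ is the component of $\Phi(\xi)$ of degree $-4n_v$, and $q\in\mathcal R_v$ by (7.2).

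Multiplying $q$ by a Weyl conjugate, we find in $\mathcal R_v$ the projector onto $H^0$. This projector is the tensor product of a lowest and a highest weight vector, so it generates $V_v\otimes V_v^\vee$ under $\mathfrak g$. ∎

### 7.2. Proof of Theorem 7.1

Put $W_v=(\mathcal R_vV_v)\otimes H^*(J)$, a stable subspace. Identify endomorphisms with tensors by Poincaré duality. If $\operatorname{End}V_v\subset\mathcal R_v$, then
$$W_v\otimes W_v\subset\mathcal R_v\otimes\operatorname{End}H^*(J). \tag{7.3}$$

Consider any of our correspondences, with $m\gg0$. Then (7.3) holds for $w$ and $u$, by Proposition 7.2. Let $W'$ be the stable subspace generated by $\Omega(W_w,W_u)$. Contracting with $\Omega\otimes\Omega^\vee$, we get $W'\otimes W'\subset\mathcal R_v\otimes\operatorname{End}H^*(J)$.

Suppose that $W'$ has a non-zero projection to $V_v\otimes H^*(J)$. Then it contains this space, by multiplicity one, and therefore
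$$\operatorname{End}V_v\subset\mathcal R_v,\qquad\Omega(W_w,W_u)\subset W_v. \tag{7.4}$$

We now check the two conditions of Proposition 6.3.

Let $v^2$ be large. By $(*)$, (7.4) applies to the correspondences of §7.1. By (7.1) and stability, $h^j$ and $h^{j-1}$ lie in $\mathcal R_vV_v$. Take a non-isotropic $t\in T$, with dual Lefschetz operator $f_t\in\mathfrak g$. The commutator of $f_t$ with multiplication by $h$ is a derivation which sends $h$ to a non-zero multiple of $t$ [LL]. So for $i\geq 2$ the class $f_t(h^i)$ is a non-zero multiple of $t\,h^{i-2}$.

Multiplication by $t$ is injective on $H_v/\mathcal R_vV_v$ below the middle degree. By descending induction, $h^i\in\mathcal R_vV_v$ for all $i\le j$. This gives condition (1).

For arbitrary $v$ and a positive correspondence, $\Omega(\mathrm{pt},D_u^{k-1})$ is a non-zero multiple of $1$. So (7.4) applies again. This gives condition (2), and also (7.3) for $v$.

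Proposition 6.3, with $L=2\dim M_v$, now gives $W_v=H^*(M_v)$. By (7.3), $\mathcal R_v=\operatorname{End}H_v$. ∎

## 8. Proof of the main result

We subtract the constants $z_v$, so that all the $\mathfrak k_v$ are good. Let $\mathfrak m_v\subset\mathfrak h(K_v)^{G_v}$ be the step of the filtration consisting of all the pieces of positive cohomological degree.

### 8.1. Generators

The classes $x_i(\gamma)$ lift to morphisms which generate $\mathfrak h(K_v)^{G_v}$ as an algebra. Their sources are as follows:

- $\mathfrak t(1-\frac i2)$, for $\gamma\in T$;
- $\mathbf 1(-\frac i2)$, for $\gamma\in\Lambda$;
- $\mathfrak h^1(J)(-\frac{i-1}2)$, for odd $i\ge3$.

We choose the lifts to be eigenvectors of $\iota$, and we use $\tau_v^K$ for $x_2|_T$.

For $x_3$ we make a specific choice. Consider $R\mathrm{Hom}(\mathcal P,\mathcal U_v)$ on $J\times M_v$, with $\mathcal P$ as in Lemma 3.5 and with $\iota$-invariant normalizations. The components of its $\mathrm{ch}_1$ and $\mathrm{ch}_2$ in $\mathfrak h^1(J)\otimes\mathfrak h(M_v)$ give anti-invariant morphisms
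$$\eta_v\colon\mathfrak h^1(\hat J)\to\mathfrak h^1(M_v),\qquad\zeta_v\colon\mathfrak h^1(\hat J)(-1)\to\mathfrak h(M_v).$$
These lift $x_1$ and $x_3$. We use the restriction of $\zeta_v$ to $K_v$.

Multiplication by a generator commutes with $\tau_v^K$. So it is an invariant morphism to the good module $\mathfrak k_v\otimes\mathfrak k_v^\vee$. The generator $\tau_v^K$ itself raises $F$ by $2$. All the others have sources of coniveau $\ge1$, so they raise $F$ by at least $1$, by Lemma 5.2.

The even generators in fact raise $F$ by $2$, because $\iota$ acts on graded pieces by parity. So do the odd generators with $i\ge5$, by Lemma 5.2(3). It remains to treat $\zeta_v$.

**Proposition 8.1.** *Multiplication by $\mathfrak m_{v_0}$ raises the filtration of $\mathfrak k_{v_0}$ by at least $2$.*

*Proof.* We already know that each $\mathfrak m_v$ raises $F$ by at least $1$. So the degree $1$ part of multiplication by $\zeta_v$ on $\mathfrak h(M_v)$ has the form
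$$X_v\otimes1+1\otimes l_v.$$
Here $X_v$ takes values in $P_v:=P(\mathfrak k_v\otimes\mathfrak k_v^\vee)$, and $l_v$ takes values in $\mathfrak h^1(J)$, acting by multiplication. We must show that $X_{v_0}=0$.

*Step 1: linear equations.* Each $X_v$ is self-adjoint and commutes with the graded operator induced by the polarization of $K_v$.

Next take a positive correspondence. The tensor $\Omega\otimes\Omega^\vee$ is unaffected by the constants that we subtracted, so it is invariant and lies in $F^0$. The degree $0$ component $\Omega_0$ of $\Omega$ is non-zero in cohomology, hence split injective. It follows that $\Omega\in F^0$. The degree $0$ part of the equation expressing the original invariance of $\Omega$ then reads $(z_v+z_w-z_u)\otimes\Omega_0=0$. So $z_u=z_v+z_w$, and the invariance statements of §6.2 remain true.

On $Z^\circ$ the Chern character is additive up to normalization. Hence
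$$\zeta_u-\zeta_v-\zeta_w=\lambda_1\eta_v+\lambda_2\eta_w$$
there, for divisor classes $\lambda_1,\lambda_2$. Extend the $\lambda_i$ to resolutions of the components of the cycle defining $\Omega$, and push them forward. The resulting classes are invariant with source $\mathbf 1(-1)$, so they lie in $F^1$. Their products with $\eta_v$ and $\eta_w$ lie in $F^2$.

Thus, modulo $F^2$, the class $(\zeta_u-\zeta_v-\zeta_w)\Omega$ is supported over $\Sigma$. A class supported over $\Sigma$ is killed by $D_w^{\dim\Sigma+1}$, and we may take $D_w$ to be $\iota$-invariant. So on graded pieces
$$D_w^{\dim\Sigma+1}\,(X_u-X_v-X_w+l_u-l_v-l_w)\,\Omega_0=0. \tag{8.1}$$

Taken together, these equations say that $(X_v,l_v)_v$ is killed by a certain morphism $f$ of $\mathbf M$ with source $\bigoplus_v(P_v\oplus\mathfrak h^1(J))$. The sum runs over the finite set of Remark 6.4.

It suffices to show that, in cohomology, the kernel of $f$ projects to zero in $P_{v_0}$. Indeed the projection to $P_{v_0}$ then factors through $f$ in cohomology. By §2.1 it does so as a morphism of Chow motives, since its source and target are summands of motives $\mathfrak h^1$.

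*Step 2: cohomological solutions.* A cohomological solution consists of classes $l_v\in H^1(J)$ and self-adjoint operators $X_v$ of degree $1$ on $H_v$ which commute with $H^2(K_v)$. The space of solutions is $\mathfrak{so}(T)$-stable.

As the solution varies, the operators $X_v$ and $[\mathfrak g_{-2},X_v]$ span a $\mathfrak g$-module. Let $W_v$ be their common kernel, tensored with $H^*(J)$. It is stable. Since $X_v(1)\in H^1(K_v)=0$, the operator $X_v$ kills the subalgebra generated by $H^2(K_v)$, and this subalgebra is $\mathfrak g$-stable. So $W_v$ contains all powers of $D_v$.

Fix $L$ and take $m\gg0$. By hard Lefschetz and Lemma 6.2, (8.1) implies that
$$(X_u-X_v-X_w+l_u-l_v-l_w)\,\Omega$$
has no component in $H^{\le L+2}(M_w)$.

The classes $x_1$ are additive. So on $Z^\circ$ the class $l_u-l_v-l_w$ is pulled back from a class $l\in H^1(M_v\times M_w)$. Contract the displayed class with $D_u^{k-1}$ and use (6.1). The terms containing $X$ vanish, and we find $l=0$.

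Hence $(X_u-X_v-X_w)\Omega$ has no component in $H^{\le L+2}(M_w)$. Applying $\mathfrak g_{-2}$, we get the corresponding statement for the commutators in degrees $\le L$. This is condition (2) of Proposition 6.3. We conclude that $W_{v_0}=H^*(M_{v_0})$, that is, $X_{v_0}=0$. ∎

### 8.2. The proof

Let $X=K_{v_0}$, which is a very general member of $\mathfrak M$, and put $\mathfrak m=\mathfrak m_{v_0}$. We have
$$\mathfrak h(X)=\mathbf 1\oplus\mathfrak m\oplus\mathfrak v .$$
The projection to $\mathbf 1$ is a zero-cycle $o$ of degree $1$. Under Poincaré duality, $\Gamma^{2n+1}(X;o)$ is the morphism
$$(\mathfrak m\oplus\mathfrak v)^{\otimes(2n+1)}\longrightarrow\mathfrak h(X)\longrightarrow\mathbf 1(-2n)$$
given by multiplication followed by the degree.

Consider a summand $\mathfrak m^{\otimes a}\otimes\mathfrak v^{\otimes b}$ with $a+b=2n+1$. By Proposition 8.1, the product of the first $a$ factors lands in pieces of cohomological degree at least $2a$. By hard Lefschetz these have coniveau $\ge2a-2n$. By Proposition 4.1, the morphism therefore factors through a motive of coniveau at least
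$$2a-2n+2b=2n+2 .$$
It vanishes by (2.1). Thus $\Gamma^{2n+1}(X;o)=0$. Intersecting with an ample class $h$ in $2n$ of the factors shows that $o$ is proportional to $h^{2n}$. In particular $o$ has rational coefficients.

A point $x$ defines an algebra morphism $\mathfrak h(X)\to\mathbf 1$. By (2.1) it kills $\mathfrak v$, and also the product of $n+1$ copies of $\mathfrak m$. This says that $(x-o)^{\times(n+1)}=0$.

Both identities specialize from the very general member of $\mathfrak M$ to every member. As $\mathfrak M$ was arbitrary, Theorem 1.2 is proved. ∎
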